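\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remarks}{Remarks}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}

\title[Collision of interfaces for V-states]{Collision of interfaces and stationary patches with many holes for the Euler and generalized SQG equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We follow, for $\alpha\in[0,1[$ and large $m$, the $m$-fold V-states that bifurcate from a thin annulus. We prove that they belong to a connected family which passes through a chain of $m$ touching vortices and ends at the regular polygon of point vortices. For the Euler equations, the two boundaries collide at exactly $m$ points and at right angles. For $\alpha\in]0,1[$ we also construct connected stationary patches with arbitrarily many holes, which do not exist for the Euler equations.
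\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the active scalar equations
\begin{equation}\label{eq}
\partial_t\theta+v\cdot\nabla\theta=0,\qquad v=-\nabla^\perp(-\Delta)^{-1+\frac\alpha2}\theta,\qquad (t,X)\in\RR\times\RR^2,
\end{equation}
with $\alpha\in[0,1[$. The value $\alpha=0$ gives the Euler equations, and the other values give the generalized surface quasi-geostrophic (gSQG) equations of \cite{CFMR}. The operator $(-\Delta)^{-1+\frac\alpha2}$ is the convolution with
$$
K(X)=-\frac1{2\pi}\log|X|\quad(\alpha=0),\qquad K(X)=\frac{\Gamma(\frac\alpha2)}{2^{2-\alpha}\pi\,\Gamma(1-\frac\alpha2)}\,|X|^{-\alpha}\quad(\alpha>0).
$$
A bounded open set $D$ is called a \emph{V-state} with angular velocity $\Omega$ if, near each point of $\partial D$, it coincides with a superlevel set of the relative stream function $K*\one_D+\frac\Omega2|X|^2$. The patch $\one_D$, rotated at the speed $\Omega$, is then a weak solution of \eqref{eq}. It is \emph{stationary} when $\Omega=0$.

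Most known V-states come from one of two perturbative constructions. The first is bifurcation from a radial patch. It was carried out from the disc by Burbea \cite{Bur} and by Hassainia and Hmidi \cite{HH}. From the annulus, it was carried out by de la Hoz, Hmidi, Mateu and Verdera \cite{HHMV} for $\alpha=0$, and by de la Hoz, Hassainia and Hmidi \cite{HHH} for $\alpha\in]0,1[$. The second construction replaces point vortices by small patches. We refer to \cite{Tur,HM,Gar,HW} for pairs and regular polygons.

Numerical experiments have long suggested that the two constructions describe the two ends of one family. Pierrehumbert and Widnall \cite{PW} and Saffman and Szeto \cite{SS} computed in 1981 periodic rows of vortices which grow, touch, and merge into a uniform layer. Dritschel \cite{Dri} computed the families of co-rotating polygons. On the analytical side, global branches were constructed from the disc by Hassainia, Masmoudi and Wheeler \cite{HMW}, and from point vortex pairs by Garc\'ia and Haziot \cite{GH}. These works do not show that a contact takes place. Some singular states have been built directly: touching counter-rotating dipoles in \cite{HT,CJS}, and rotating patches with right-angle corners in \cite{HTZ}. To our knowledge, no family of V-states has been proved to change its topology. The recent monograph \cite[Section 8.3]{Hm} lists the collision of distinct boundary components among the open problems of the global theory, together with patches of higher connectivity.

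The second of these problems has seen recent progress for the Euler equations, for which rotating patches with several holes were obtained in \cite{BCGHM,XZ}. Such patches cannot be stationary, since every stationary Euler patch is radial \cite{GPSY}. For $\alpha>0$, simply connected stationary patches are still discs \cite{GPSY}, while G\'omez-Serrano \cite{GS} found non-radial ones with one hole. We know of no connected stationary patch with more than one hole.

We address both problems for large symmetry. We set
$$
S=S_R\triangleq\big\{R-1<|X|<R+1\big\},
$$
and we give pairs $(R,D)$ the topology of convergence of $R$ and of $\one_D$ in $L^1$.

\begin{theorem}\label{main}
Let $\alpha\in[0,1[$. There exist $\lambda_*>0$ and $m_0$ such that, for every $m\ge m_0$, there is a connected set $\cC_m$ of pairs $(R,D)$, where $D\subset S_R$ is an $m$-fold V-state, with the following properties.
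\begin{enumerate}
\item $\cC_m$ contains an annulus $S_{R_m}$ which is a limit of non-radial doubly connected elements of $\cC_m$, and $R_m/m\to\lambda_*$ as $m\to\infty$.
\item $R$ is unbounded on $\cC_m$. As $R\to\infty$ in $\cC_m$, the set $D$ consists of $m$ Jordan domains, asymptotic in the $C^1$ sense to the unit discs centered at the points $Re^{2i\pi j/m}$.
\item There is a continuous function $h$ on $\cC_m$, taking both signs, such that:
\begin{itemize}
\item if $h>0$, then $D$ is connected and surrounds the origin;
\item if $h=0$, then $D$ has $m$ simply connected components, and consecutive components touch, at stagnation points of the relative flow;
\item if $h<0$, then $D$ consists of $m$ Jordan domains of class $C^1$ with disjoint closures.
\end{itemize}
\item Let $\alpha=0$. If $h\neq0$, then $\partial D$ is of class $C^1$. If $h=0$, there are exactly $m$ contact points, and each vortex has a right-angle corner at each of its two contact points. At least one of these touching states is a limit of a connected family of doubly connected V-states containing $S_{R_m}$.
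\end{enumerate}
\end{theorem}

\begin{theorem}\label{stat}
Let $\alpha\in]0,1[$. For every sufficiently large $m$ there is a connected set of $m$-fold stationary patches which contains
\begin{enumerate}
\item a union of two concentric annuli;
\item a patch in which the gap between the annuli has become a chain of $m$ touching holes;
\item a connected patch with exactly $m+1$ holes and boundary of class $C^{2-\alpha}$.
\end{enumerate}
\end{theorem}

\begin{remarks}
\begin{enumerate}
\item The number $\lambda_*$ is defined by the dispersion relation \eqref{disp}. For $\alpha=0$ it is the root of $2/\lambda=1+e^{-2/\lambda}$. This is the thin annulus limit of the threshold $1+b^m=m(1-b^2)/2$ of \cite{HHMV}, where $b$ is the ratio of the radii.
\item Letting $m\to\infty$, we obtain a family of periodic rows of the kind computed in \cite{PW,SS}, for every $\alpha\in[0,1[$. See Corollary \ref{row}.
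\item The integer $m_0$ comes from a compactness argument and is not explicit. Small values of $m$, in particular the co-rotating pair, are not covered, and neither is the range $\alpha\geq1$. We do not claim that $\cC_m$ is a curve, and for $\alpha>0$ we do not determine the shape of the contact.
\end{enumerate}
\end{remarks}

Let us outline the proofs. The starting point is the idea of \cite{HHH}. When both boundaries of an annulus are free, the linearized operator is a Fourier multiplier with values in $2\times2$ matrices, and the monotonicity of its eigenvalues in the frequency singles out one critical mode. As in \cite{GS}, our parameter is the shape of the annulus. We choose $\Omega$ so that the two boundaries lie on the \emph{same} level of the relative stream function, which is what allows them to meet. The unknown is the set $D$ and not a parametrization of its boundary, so the equation keeps its meaning through a collision.

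We work with patches that are monotone in the angle, which is the nodal property of \cite{HMW,GH}. In this class the fixed point index of the annulus jumps from $1$ to $0$ at the critical mode, as in the theory of Rabinowitz and Dancer \cite{Rab,Dan}. Two estimates control the resulting continuum. The first says that a non-radial solution cannot have a long boundary arc, and this forces the annulus to break. The second excludes every other degeneration, by moving planes applied to the limit problem on a straight strip.

For Theorem \ref{stat} we use another observation of \cite{HHH}: when $\alpha>0$, a hole produces negative angular velocities. A thick annulus therefore contains a circle at rest. We open a thin gap along this circle, and the gap breaks up by the same mechanism.

Several tools are borrowed. Fixed point maps defined through level sets were used for patches in \cite{HT,HTZ}. The decomposition of $K$ into Gaussians is close in spirit to \cite{HXX}. Moving planes in integral form are due to \cite{CLO}, and the analysis of the corner adapts that of \cite{ASW}. Periodic patterns bent along a large circle appear, for the liquid drop model, in \cite{dPMZ}.

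The paper is organized as follows. Section \ref{s2} contains the formulation of the problem and Section \ref{s3} the tools. The a priori estimates are proved in Section \ref{s4} and the spectral study is made in Section \ref{s5}. Theorem \ref{main} is proved in Sections \ref{s6} and \ref{s7}, and Theorem \ref{stat} in Section \ref{s8}.

\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item We identify $\RR^2$ with $\mathbb C$ and write $X=re^{i\varphi}$. Always $m\ge2$ and $R\ge3$, and
$$x=r-R,\qquad s=R\varphi,\qquad \lambda=R/m.$$
As $R\to\infty$, the pair $(x,s)$ converges locally to the Cartesian coordinates centered at the point $R$, which we also denote by $(x,s)$.
\item $\Sigma_n\triangleq\{0<\varphi<\pi/n\}$. The \emph{neck rays} are the rays $\varphi\in\frac\pi m+\frac{2\pi}m\mathbb Z$.
\item A bounded function $\sigma\geq0$, compactly supported in $\RR^2\setminus\{0\}$, is \emph{monotone} if it is even and $2\pi/m$-periodic in $\varphi$, and nonincreasing in $\varphi\in]0,\pi/m[$.
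\item The constants $c,C>0$ depend only on $\alpha$ unless otherwise stated.
\end{itemize}

\section{Boundary equations}\label{s2}

For a monotone function $\sigma$ supported in $\overline S$, we define
\begin{equation}\label{defu}
u=u[\sigma]\triangleq K*\sigma+\frac\Omega2|X|^2-c_0,
\end{equation}
where the constants $\Omega$ and $c_0$ are determined by two conditions on the real axis,
\begin{equation}\label{pin}
u(R-1)=u(R+1)=0.
\end{equation}
Thus $2R\,\Omega=K*\sigma(R-1)-K*\sigma(R+1)$. Since $\alpha<1$, the function $u$ belongs to $C^{1,\beta}_{\rm loc}$ for all $\beta<1-\alpha$, and to $C^{2-\alpha}_{\rm loc}$ if $\alpha>0$. We shall see in Lemma \ref{mono} that $u$ is nonincreasing in $\varphi\in[0,\pi/m]$. Hence
\begin{equation}\label{edge}
u\le0\quad\text{on }\partial S.
\end{equation}

Let $\cK$ be the set of monotone functions $\rho\le1$ supported in $\overline S$. In the variables $(x,m\varphi)$ this set does not depend on $R$ or $m$. We give it the weak-$*$ topology, which coincides with that of $H^{-1}$. Then $\cK$ is a compact convex subset of a Hilbert space. For fixed $m$, the map $(R,\rho)\mapsto u[\rho]$ is continuous with values in $C^1_{\rm loc}$.

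We call $\rho\in\cK$ a \emph{solution} if $u=u[\rho]$ satisfies
\begin{equation}\label{sol}
\one_{\{u>0\}}\le\rho\le\one_{\{u\ge0\}}\quad\text{a.e. in }S.
\end{equation}
This is a closed condition on $(R,\rho)$. When $\{u=0\}\cap S$ is negligible, it reads
$$
\rho=\Phi_R(\rho),\qquad\text{where}\quad \Phi_R(\rho)\triangleq\chi_{u[\rho]},\qquad \chi_u\triangleq\one_{\{u>0\}\cap S}.
$$
The map $\Phi$ takes values in $\cK$, and it is continuous at every $(R,\rho)$ for which $\{u=0\}\cap S$ is negligible. To stay away from the trivial solution $\rho=0$, we shall use the continuous functional
$$
M(\rho)\triangleq\int_{-1}^1\int_{-1}^1\rho\,dx\,ds.
$$

\section{Tools}\label{s3}

\subsection{Green functions of sectors}
For an open set $O$ with Dirichlet heat kernel $p^O_t$, we set
\begin{equation}\label{green}
G_O(X,Y)\triangleq\frac1{\Gamma(1-\frac\alpha2)}\int_0^\infty p_t^O(X,Y)\,t^{-\frac\alpha2}\,dt .
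\end{equation}
This kernel is symmetric, positive if $O$ is connected, and increasing with $O$. By scaling, if $O$ contains a disc $B_{2N}(Q)$, then
\begin{equation}\label{low}
G_O(X,Y)\ge cN^{-\alpha}\qquad\text{for }X,Y\in\overline{B_N(Q)}.
\end{equation}
Differences of values of $K$ are given by \eqref{green} with the heat kernel of the plane. The method of images therefore yields, for every integer $n\ge1$,
$$
G_n(X,Y)\triangleq G_{\Sigma_n}(X,Y)=\sum_{j=0}^{n-1}\Big[K\big(X-e^{2i\pi j/n}Y\big)-K\big(X-e^{2i\pi j/n}\overline Y\big)\Big].
$$
We write $G_n\nu=\int_{\Sigma_n}G_n(\cdot,Y)\,d\nu(Y)$.

\begin{lemma}\label{mono}
Let $\sigma$ be monotone. Then $-\partial_\varphi\sigma$ is a nonnegative measure on $\Sigma_m$ and
$$
-\partial_\varphi(K*\sigma)=G_m(-\partial_\varphi\sigma)\quad\text{in }\Sigma_m.
$$
This function is positive in $\Sigma_m$ unless $\sigma$ is radial.
\end{lemma}

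\begin{proof}
The convolution with $K$ commutes with $\partial_\varphi$, and $\partial_\varphi\sigma$ is odd with respect to both sides of $\Sigma_m$. This gives the identity almost everywhere. The variation of $\sigma$ on circles is uniformly bounded, so $|\partial_\varphi\sigma|$ gives mass $O(\delta)$ to discs of radius $\delta$. As $\alpha<1$, both sides of the identity are continuous. The last assertion follows from $G_m>0$.
\end{proof}

From now on we write
$$
w\triangleq-\partial_\varphi u,\qquad \nu_u\triangleq-\partial_\varphi\chi_u\quad\text{on }\Sigma_m.
$$
For a non-radial solution we have $w>0$ in $\Sigma_m$. Hence $\{u=0\}$ is negligible, $\rho=\chi_u$, and
\begin{equation}\label{weq}
w=G_m\nu_u\quad\text{in }\Sigma_m.
\end{equation}

\subsection{Fixed point index and continua}
Let $\Phi$ be a continuous map from a relatively open subset of a compact convex set into that set. Let $F$ be a compact set of fixed points which is open in the set of all fixed points. The index $\operatorname{ind}(\Phi,F)\in\mathbb Z$ has the following properties \cite{GD}.
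\begin{itemize}
\item The fixed point of a constant map has index $1$.
\item Let $\Phi_\tau$, $\tau\in[a,b]$, be a continuous family. If $F$ is compact and open in the set of pairs $(\tau,\rho)$ with $\Phi_\tau(\rho)=\rho$, then the index of the slice $F_\tau$ does not depend on $\tau$.
\item If $\operatorname{ind}(\Phi_0,F)\neq0$, then $\Phi_\tau$ has a fixed point in any given neighborhood of $F$ when $\tau$ is small enough.
\end{itemize}
We also use three facts of point set topology \cite{Why}.
\begin{itemize}
\item[(T1)] A compact component of a locally compact metric space has arbitrarily small compact open neighborhoods.
\item[(T2)] If $V$ is a proper, relatively compact, open subset of a connected locally compact metric space, the closure of each component of $V$ meets $\partial V$.
\item[(T3)] In a compact metric space, the upper limit of a sequence of connected sets is connected, provided the lower limit is not empty.
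\end{itemize}

\section{A priori estimates}\label{s4}

\subsection{Uniform bounds}

\begin{lemma}\label{bound}
Let $\sigma\le2$ be monotone and supported in $\overline S$, and let $u=u[\sigma]$.
\begin{enumerate}
\item There is $\Lambda=\Lambda(\alpha)$ such that $|\partial_ru|\le\Lambda$ in $\overline S$ and $|\Omega|\le\Lambda/R$.
\item Let $R_k\to\infty$ and assume that $\sigma_k(R_k+\cdot)$ converges weakly-$*$ to $\rho$. Then $u_k(R_k+\cdot)$ converges in $C^1_{\rm loc}$ to the unique function $U$ which is even in $s$, vanishes at $(\pm1,0)$, and satisfies
\begin{equation}\label{limU}
\nabla U(X)-\nabla U(X')=\int\big[\nabla K(X-Y)-\nabla K(X'-Y)\big]\rho(Y)\,dY.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} From $2X\cdot(X-Y)=|X|^2-|Y|^2+|X-Y|^2$ we get, for $X,Y\in\overline S$,
$$
\Big|\frac X{|X|}\cdot\nabla K(X-Y)\Big|\le C\,\frac{\min(|X-Y|,2)}{|X-Y|^{2+\alpha}}+\frac{C}{R\,|X-Y|^{\alpha}}.
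$$
Since $|S\cap B_N(X)|\le C\min(N,R)$, the integral of the right-hand side over $Y\in S$ is bounded. This controls $\partial_rK*\sigma$, then $R\Omega$, and then $\partial_ru$.

{\bf(2)} For $X,X'$ in a bounded set, the bracket in \eqref{limU} is $O(|Y|^{-2-\alpha})$ at infinity. The part of the annulus at distance greater than $N$ thus contributes $O(N^{-1-\alpha})$, uniformly in $k$. Moreover $\Omega_k\to0$, and $\nabla u_k(R_k)$ is bounded by (1) and by symmetry. The local $C^{1,\beta}$ bounds give compactness, and every limit has the stated properties. These determine $U$, because \eqref{limU} determines it up to an affine function.
\end{proof}

When $\rho$ is the indicator function of the strip $\{|x|<1\}$, which we call \emph{the layer}, the function $U$ is the even function $W(x)$ given by
$$
W'(x)=\int_\RR\big[K(x+1,s)-K(x-1,s)\big]\,ds,\qquad W(\pm1)=0.
$$
We have $W'(x)<0$ for $x>0$. We set
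$$
g\triangleq-W'(1)>0,\qquad d(u)\triangleq\sup_{S}\big(|u-W(x)|+|\partial_ru-W'(x)|\big).
$$
There is $\eta_0>0$ such that, if $d(u)\le\eta_0$ and \eqref{edge} holds, then
\begin{equation}\label{graphs}
\{u>0\}\cap S=\{r_-(\varphi)<r<r_+(\varphi)\},
\end{equation}
where $r_\pm$ are $C^1$ functions whose graphs form the zero set of $u$ in $\overline S$. As $d(u)\to0$, we have $r_\pm-R\to\pm1$ and $|\partial_ru|\to g$ on these graphs, uniformly. If in addition $u$ is radial, then $\chi_u=\one_S$ by \eqref{pin}. Lemma \ref{bound} shows that $d(u[\one_S])\to0$ as $R\to\infty$. In particular the annulus is a solution for large $R$.

\subsection{Long arcs}
The next lemma is responsible for the change of topology. It is valid for all $m\ge2$.

\begin{lemma}\label{break}
There exist $N_0$ and $\lambda_2>N_0/\pi$, depending only on $\alpha$, such that every non-radial solution with $\lambda\ge\lambda_2$ satisfies $u<0$ at all points of $\overline S$ with $N_0\le s\le\pi\lambda$.
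\end{lemma}

\begin{proof}
Let $N\ge2$ and $\pi\lambda\ge8N$. Assume that $u\ge0$ at a point of $\overline S$ with $5N\le s\le\pi\lambda$. We shall bound $N$. Let $Q$ be the point $x=0$, $s=4N$. The disc $B_{2N}(Q)$ is contained in $\Sigma_m$, and the compact set
$$
E\triangleq\big\{X\in\overline S:\ u(X)=0,\ |s-4N|\le N/2\big\}
$$
is contained in $\overline{B_N(Q)}$. Since $w>0$, the function $u$ is negative on $\partial S\cap\Sigma_m$, and it is positive somewhere on each radial segment of $S$ with $0<s<5N$. So $E$ meets every ray with $|s-4N|\le N/2$.

In $S\cap\Sigma_m$, the zero set of $u$ is a $C^1$ graph $\varphi=\gamma(r)$ with $\gamma'=\partial_ru/w$, and $\nu_u$ is the measure $r\,dr$ carried by this graph. Let $J$ be the set of radii of the points of $E$, and let $w_0\triangleq\min_Ew>0$. Then
$$
\frac NR\le\int_J|\gamma'|\,dr\le\frac{\Lambda|J|}{w_0}.
$$
We evaluate \eqref{weq} at a point of $E$ where $w=w_0$, and use \eqref{low}:
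$$
w_0\ge cN^{-\alpha}\,\frac R2\,|J|\ge\frac c{2\Lambda}\,N^{1-\alpha}\,w_0 .
$$
Thus $N^{1-\alpha}\le2\Lambda/c$. It remains to fix $N$ violating this inequality and to take $N_0=5N$, $\lambda_2=8N/\pi$.
\end{proof}

\subsection{The limit problem}
A \emph{profile} is a pair $(\rho,U)$ with the following properties. The function $\rho$ is nonzero and supported in $\{|x|\le1\}$. The function $U$ is associated with $\rho$ as in Lemma \ref{bound}, and $\one_{\{U>0\}}\le\rho\le\one_{\{U\ge0\}}$ in the strip. Both functions are even in $s$. Finally, either they are $2\pi\lambda$-periodic in $s$ and nonincreasing on $]0,\pi\lambda[$ for some $\lambda>0$, or they are nonincreasing in $s>0$ and $\rho$ has compact support.

\begin{lemma}\label{prof}
Let $(\rho,U)$ be a profile.
\begin{enumerate}
\item $U$ is even in $x$, $\partial_xU<0$ for $x>0$, and $\rho=\one_{\{U>0\}}$.
\item If $\rho$ does not depend on $s$, it is the layer. If $\rho$ has compact support, it is the indicator function of the unit disc, and $\nabla U\ne0$ on the unit circle.
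\item There is $\varepsilon_0=\varepsilon_0(\alpha)>0$ such that $M(\rho)\ge2\varepsilon_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf(1)} By \eqref{limU} we have $\partial_xU=\partial_xK*\rho+\beta$ for some constant $\beta$, the integral being absolutely convergent. In the strip, $\rho\,\partial_xU=\partial_x(U_+)$ almost everywhere, and $U\le0$ on $\{x=\pm1\}$. So the integral of $\rho\,\partial_xU$ over one period vanishes (over the whole strip if $\rho$ has compact support). The integral of $\rho\,\partial_xK*\rho$ vanishes too, because $\partial_xK$ is odd. Hence $\beta=0$. It follows that $U$ decreases strictly with $|x|$ in $\{|x|\ge1\}$, and therefore
\begin{equation}\label{allplane}
\one_{\{U>0\}}\le\rho\le\one_{\{U\ge0\}}\quad\text{a.e. in }\RR^2.
\end{equation}
In the periodic case, the set $\{U\ge0\}$ is compact modulo the period. In the other case it is compact, since then $U=K*\rho-K*\rho(1,0)$.

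Let $X^a$ be the reflection of $X$ in the line $\{x=a\}$, and let $H_a=\{x>a\}$. For $X\in H_a$,
$$
U(X^a)-U(X)=\int_{H_a}\big[K(X-Y)-K(X^a-Y)\big]\big(\rho(Y^a)-\rho(Y)\big)\,dY,
$$
and the first bracket is positive. Call $a$ \emph{good} if $\rho(Y^a)\ge\rho(Y)$ a.e. in $H_a$. This is a closed condition. It holds for $a\ge1$ and fails for $a\le-1$.

Suppose that $a$ is good and that $\rho$ is not symmetric about $\{x=a\}$. The formula, together with its $x$-derivative on the line $\{x=a\}$, shows that the continuous function
$$
q_a(X)\triangleq\frac{U(X^a)-U(X)}{x-a}
$$
is positive on $\overline{H_a}$. On the line it equals $-2\partial_xU$. By compactness, $q_{a'}>0$ on $\overline{H_{a'}}\cap\{U\ge0\}$ for $a'$ close to $a$, and then $a'$ is good by \eqref{allplane}.

Let $a_0$ be the smallest number such that every $a\ge a_0$ is good. We have just seen that $\rho$, and hence $U$, must be symmetric about $\{x=a_0\}$. There is no other vertical axis of symmetry, since $\rho$ is supported in a strip. Thus $q_a>0$ for $a>a_0$, which gives $\partial_xU<0$ in $H_{a_0}$. The conditions $U(\pm1,0)=0$ force $a_0=0$. The zero set of $U$ is then negligible, and (1) follows.

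{\bf(2)} The first assertion follows from (1). If $\rho$ has compact support, the same argument applies in every direction. All the axes of symmetry pass through the center of mass, which is the origin. So $U$ is radial with negative radial derivative, and $U(1,0)=0$.

{\bf(3)} Write $M=M(\rho)>0$ and $\rho=\one_{\{|x|<\ell(s)\}}$. For $x\in[\frac12,1]$,
$$
-\partial_xU(x,0)=\int_\RR\big[K(x-\ell(s),s)-K(x+\ell(s),s)\big]\,ds\ge c\int_{-1}^1\ell(s)\,ds.
$$
Consequently $U(\frac12,0)\ge cM$. If $U(\frac12,s)>0$ for all $|s|<1$, then $M\ge2$. Otherwise let $s_0\in]0,1[$ be the first zero of $U(\frac12,\cdot)$. Then $M\ge2s_0$, and
$$
cM\le U(\tfrac12,0)\le\frac M2\,\sup_{|s|\le1}\big|\partial_sU(\tfrac12,s)\big|.
$$
So the supremum is at least $2c$. On the other hand, by monotonicity and periodicity, the mass of $\rho$ in any band $\{s_1<s<s_1+1\}$ is at most $2M$. Since $\partial_sU(\frac12,0)=0$, formula \eqref{limU} shows that the supremum tends to $0$ with $M$, uniformly over all profiles. Thus $M$ is bounded below.
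\end{proof}

A solution is said to be \emph{admissible} if $M(\rho)\ge\varepsilon_0$.

\begin{proposition}\label{comp}
Let $\rho_k$ be admissible solutions with parameters $R_k\to\infty$ and $m_k\geq 2$, and assume that $\lambda_k\to\lambda\in[0,\infty]$. Along a subsequence, $(\rho_k,u_k)(R_k+\cdot)$ converges to a profile. This profile is
\begin{enumerate}
\item the layer, if $\lambda=0$ or if the $\rho_k$ are radial; in these cases $d(u_k)\to0$;
\item $2\pi\lambda$-periodic, if $0<\lambda<\infty$;
\item the unit disc, if $\lambda=\infty$ and the $\rho_k$ are not radial.
\end{enumerate}
\end{proposition}

\begin{proof}
We extract a weak-$*$ limit and apply Lemma \ref{bound}. The inequalities \eqref{sol}, the symmetries, the monotonicity and the bound $M\ge\varepsilon_0$ pass to the limit. In case (1) the limit does not depend on $s$. The convergence $d(u_k)\to0$ follows because $u_k$ is determined by its values in a bounded range of $s$. In case (3) the limit has compact support by Lemma \ref{break}. We conclude with Lemma \ref{prof}.
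\end{proof}

\section{Spectral study}\label{s5}

\subsection{Linearized operator}
Assume that $d(u)\le\eta_0$, that \eqref{edge} holds, and that $w>0$ in $\Sigma_m$. Let $X_\pm(s)$ be the point of argument $s/R$ on the graph $r_\pm$ of \eqref{graphs}. Since $|r_\pm'|=w/|\partial_ru|$, the measure $\nu_u$ is carried by the two graphs, where it equals
$$
w(X_\pm(s))\,a_\pm(s)\,ds,\qquad a_\pm\triangleq\frac{r_\pm}{R\,|\partial_ru(X_\pm)|}.
$$
For an integer $n\ge1$ we define an operator on pairs $f=(f_+,f_-)$ of functions on $]0,\pi R/n[$ by
$$
(\cA_nf)_i(s)\triangleq\sum_{j=\pm}\int_0^{\pi R/n}G_n\big(X_i(s),X_j(s')\big)\,f_j(s')\,a_j(s')\,ds'.
$$
It is symmetric in the space $L^2$ with weights $a_\pm$, and $\|\cA_n\|$ denotes its norm there. If $f_\pm=w\circ X_\pm$, the trace of $G_m\nu_u$ on the graphs is $\cA_mf$.

\subsection{Monotonicity of the eigenvalues}
For $k>0$ and $z\ge0$ we set
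$$
H(k,z)\triangleq\frac1{\Gamma(1-\frac\alpha2)}\int_0^\infty e^{-k^2t-\frac{z^2}{4t}}\,\frac{t^{-\frac\alpha2}}{\sqrt{4\pi t}}\,dt,\qquad
\mathcal M(k)\triangleq\frac1g\begin{pmatrix}H(k,0)&H(k,2)\\H(k,2)&H(k,0)\end{pmatrix}.
$$
The matrix $\mathcal M(k)$ is the counterpart for the layer of the multiplier of \cite{HHH}. Its eigenvalues are positive, and the larger one is
$$
\mu(k)=\frac{H(k,0)+H(k,2)}g.
$$
The integral formula shows that $\mu$ is continuous and strictly decreasing. Since $H(k,2)\le H(k,0)=Ck^{\alpha-1}$, it maps $]0,\infty[$ onto itself. We define $\lambda_*$ by
\begin{equation}\label{disp}
\mu(1/\lambda_*)=1.
\end{equation}
For $\alpha=0$ one finds $g=1$ and $\mu(k)=(1+e^{-2k})/(2k)$.

\begin{lemma}\label{norm}
If $R\to\infty$, $d(u)\to0$ and $R/n\to\lambda'\in]0,\infty[$, then $\|\cA_n\|\to\mu(1/\lambda')$.
\end{lemma}

\begin{proof}
The translated sectors $\Sigma_n-R$ converge to the strip $\{0<s<\pi\lambda'\}$, smoothly on compact sets. Their Dirichlet heat kernels converge accordingly, and they are dominated by the heat kernel of the half-plane $\Sigma_1$. Moreover $X_\pm(s)-R\to(\pm1,s)$ and $a_\pm\to1/g$ uniformly. So the kernel of $\cA_n$ converges pointwise off the diagonal. It is dominated as follows:
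$$
G_n(X_i(s),X_j(s'))\le G_1(X_i(s),X_j(s'))\le C(\lambda')\,|s-s'|^{-\frac{1+\alpha}2}.
$$
The part of the kernel near the diagonal has small norm by the Schur test. The rest converges in Hilbert--Schmidt norm. After rescaling the interval, $\cA_n$ therefore converges in operator norm.

Separating variables in the heat kernel of the strip, we see that the limit operator acts on the mode $\sin(js/\lambda')$, $j\ge1$, as the matrix $\mathcal M(j/\lambda')$. By the monotonicity of $\mu$, its norm is $\mu(1/\lambda')$.
\end{proof}

\begin{proposition}\label{spec}
For every $\delta\in]0,\lambda_*[$ there exist $\eta\in]0,\eta_0]$ and $R_0$ with the following property. Let $R\ge R_0$, and let $u$ be as above with $d(u)\le\eta$.
\begin{enumerate}
\item If $w\le G_m\nu_u$ in $\Sigma_m$, then $\lambda\ge\lambda_*-\delta$.
\item If $w\ge G_m\nu_u$ in $\Sigma_m$, then $\lambda\le\lambda_*+\delta$.
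\end{enumerate}
\end{proposition}

\begin{proof}
Let $f_\pm=w\circ X_\pm$ on $]0,\pi\lambda[$.

{\bf(1)} Assume that $\lambda<\lambda'\triangleq\lambda_*-\delta$, and take $n=\lfloor R/\lambda'\rfloor\le m$. Then $G_m\le G_n$, so the extension of $f$ by zero satisfies $0\le f\le\cA_nf$. Hence $\|\cA_n\|\ge1$. Since $\mu(1/\lambda')<1$, this contradicts Lemma \ref{norm} when $\eta$ is small and $R_0$ is large.

{\bf(2)} Assume that $\lambda>\lambda'\triangleq\lambda_*+\delta$, and take $n=\lceil R/\lambda'\rceil\ge m$. The restriction of $f$ to $]0,\pi R/n[$ is positive and satisfies $\cA_nf\le f$. The Schur test gives $\|\cA_n\|\le1$, whereas $\mu(1/\lambda')>1$.
\end{proof}

\section{Global bifurcation}\label{s6}

\subsection{Geometry of the solutions}
We fix $\delta=\lambda_*/2$, with the corresponding $\eta$ and $R_0$ of Proposition \ref{spec}. Arguing by contradiction with Proposition \ref{comp} and Lemma \ref{prof}, we may increase $R_0$ and find $\lambda_1\in]0,\lambda_*/2[$ such that, for $R\ge R_0$, we have $d(u[\one_S])<\eta/2$ and every admissible solution satisfies:
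\begin{itemize}
\item[(a)] $M(\rho)>\varepsilon_0$;
\item[(b)] $u>0$ on the real segment $]R-1,R+1[$, and $\partial_ru(R\pm1)\ne0$;
\item[(c)] $d(u)<\eta$ if $\rho$ is radial or if $\lambda\le\lambda_1$.
\end{itemize}
By (c), the only radial admissible solution is $\one_S$. By (c), \eqref{weq} and Proposition \ref{spec}, there is no other admissible solution when $\lambda\le\lambda_1$.

We now fix $m\ge m_0\ge R_0/\lambda_1$ and use $\lambda=R/m$ as the parameter. Let $\cS$ be the set of admissible solutions $(\lambda,\rho)$ with $\lambda\ge\lambda_1$. It is closed in $[\lambda_1,\infty[\times\cK$, and it contains the line of annuli $\cT\triangleq\{(\lambda,\one_S):\lambda\geq\lambda_1\}$. On $\cS$ we define
$$
D\triangleq\{u>0\}\cap S,\qquad h\triangleq\max_{|r-R|\le1}u\big(re^{i\pi/m}\big).
$$
The elements $\rho=\one_D$ of $\cS$ are indicator functions, so the weak-$*$ and $L^1$ topologies agree on $\cS$. The function $h$ is continuous.

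\begin{lemma}\label{geom}
For every element of $\cS$, the set $D$ is a V-state, and $\nabla u\ne0$ at the points of $\partial D$ outside the neck rays. The three alternatives of Theorem \ref{main}(3) hold.
\end{lemma}

\begin{proof}
This is clear for the annulus. Otherwise $w>0$ in $\Sigma_m$, so the only zeros of $u$ on $\partial S$ are the points $(R\pm1)e^{2i\pi j/m}$. By (b), $u$ is negative just outside $\overline S$ near these points. Thus $D=\{u>0\}$ in a neighborhood of $\overline D$, and $D$ is a V-state. The assertion on $\nabla u$ follows from (b) and from $w>0$. For the same reasons,
$$
D\cap\{|\varphi|<\pi/m\}=\{|r-R|<1,\ |\varphi|<\gamma(r)\},
$$
where $\gamma$ is continuous, takes values in $]0,\pi/m]$, and tends to $0$ at $R\pm1$. This set is homeomorphic to a disc.

If $h>0$, then $D$ contains a circle centered at the origin, and this circle joins the $m$ pieces. If $h\le0$, the pieces are the components of $D$. Their closures meet exactly at the zeros of $u$ on the neck rays in $\overline S$, and such zeros exist only if $h=0$. At these points $\partial_ru=0$ by maximality, and $\partial_\varphi u=0$ by symmetry.
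\end{proof}

\subsection{Index of the annulus}
The map $\Phi$ is continuous on the open set
$$
\mathcal U\triangleq\big\{(\lambda,\rho):\ M(\rho)>\varepsilon_0,\ \text{and }\rho\text{ is non-radial or }d(u[\rho])<\eta\big\}.
$$
By (a) and (c), its set of fixed points in $\mathcal U$ is exactly $\cS$. Let $Z$ be the closure of $\cS\setminus\cT$. Proposition \ref{spec} and \eqref{weq} give
\begin{equation}\label{ZT}
Z\cap\cT\subset\{|\lambda-\lambda_*|\le\delta\}.
\end{equation}

\begin{lemma}\label{index}
The index of $\one_S$ is $1$ for $\lambda<\lambda_*-\delta$, and $0$ for $\lambda>\lambda_*+\delta$.
\end{lemma}

\begin{proof}
Let $\lambda<\lambda_*-\delta$. On the open set $\{d(u[\rho])<\eta\}$, consider the homotopy
$$(1-\tau)\one_S+\tau\,\Phi(\rho),\qquad\tau\in[0,1].$$
A non-radial fixed point would satisfy $0<w=\tau\,G_m\nu_u$, which Proposition \ref{spec}(1) excludes. For a radial fixed point we have $\Phi(\rho)=\one_S$, hence $\rho=\one_S$. So the index is that of a constant map.

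Let $\lambda>\lambda_*+\delta$. Put $\sigma_0=(1+\cos m\varphi)\one_S$, and consider $\rho\mapsto\chi_{u[\rho+\tau\sigma_0]}$ for $\rho$ near $\one_S$ and small $\tau\ge0$. If the index were not zero, this map would have, for small $\tau>0$, a fixed point with $d(u)<\eta$, where $u=u[\rho+\tau\sigma_0]$. By Lemma \ref{mono},
$$
w=G_m\nu_u+\tau\,G_m(-\partial_\varphi\sigma_0)>G_m\nu_u .
$$
This contradicts Proposition \ref{spec}(2).
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)--(3)}
We claim that some component of $Z$ meets $\cT$ and is unbounded. Suppose that this is false. The set $Z\cap\cT$ is compact by \eqref{ZT}, and each of its points lies in a compact component of $Z$. By (T1), it is contained in a compact set $Z_1$ which is open in $Z$. The complement of $\cT\cup Z_1$ in $\cS$ is the closed set $Z\setminus Z_1$. Hence $\cT\cup Z_1$ is open and closed in $\cS$, and the index of its slices does not depend on $\lambda$. But these slices reduce to $\{\one_S\}$ both for $\lambda=\lambda_1$ and for large $\lambda$. This contradicts Lemma \ref{index}.

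Let $\cC_m$ be such a component. By connectedness, some point of $\cC_m\cap\cT$ is a limit of points of $\cC_m\setminus\cT$. Nearby solutions are doubly connected by \eqref{graphs}. Proposition \ref{spec}, applied with arbitrarily small $\delta$, shows that $R_m/m\to\lambda_*$. This proves (1).

For large $\lambda$ the elements of $\cC_m$ are not radial, by \eqref{ZT}. Lemma \ref{break} gives $h<0$ and confines each component to a bounded range of $s$. Proposition \ref{comp}(3) and Lemma \ref{prof}(2) then give (2). Finally $h>0$ at the annulus, so (3) follows from Lemma \ref{geom}. \qed

\begin{corollary}\label{row}
Let $\alpha\in[0,1[$. There is a connected set of pairs $(\lambda,\rho)\in]0,\infty]\times L^\infty$, for the weak-$*$ topology, with the following properties. If $\lambda<\infty$, then $\rho$ is a stationary patch of period $2\pi\lambda$ in $s$. The layer occurs for $\lambda=\lambda_*$ and for no other value. The unit disc occurs for $\lambda=\infty$, and it is the only element with that value. The set contains a row of vortices in which consecutive vortices touch at a single point.
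\end{corollary}

\begin{proof}
Translate the elements of $\cC_m$ by $-R$, and take the upper limit of these sets as $m\to\infty$. The lower limit contains the layer with $\lambda=\lambda_*$, so the upper limit is connected by (T3). By Proposition \ref{comp} its elements are profiles, and the disc is the element with $\lambda=\infty$. Each element is a limit of non-radial solutions, so by Proposition \ref{spec} the layer occurs only at $\lambda_*$. The number $U(0,\pi\lambda)$ is continuous where $\lambda<\infty$, positive at the layer, and negative near the disc. It must therefore vanish somewhere, and we conclude with Lemma \ref{prof}(1).
\end{proof}

\section{The contact for the Euler equations}\label{s7}

In this section $\alpha=0$.

\begin{proposition}\label{corner}
Let $m$ be large enough. Assume that an element of $\cS$ satisfies $u(O)=0$ and $\nabla u(O)=0$ at some $O\in\overline S$. Then $h=0$, the point $O$ lies on a neck ray, and it is the only zero of $u$ in $\overline S$ on that ray. Near $O$, the zero set of $u$ consists of four $C^1$ arcs issuing from $O$, each making an angle $\pi/4$ with the line of the ray.
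\end{proposition}

\begin{proof}
By Lemmas \ref{geom} and \ref{break}, the solution is not radial, $\lambda\in[\lambda_1,\lambda_2]$, and we may assume that $O$ lies on the ray $\varphi=\pi/m$. By Proposition \ref{comp} and Lemma \ref{prof}(1), $|O|-R$ is uniformly small for large $m$. We use the conformal coordinates
$$
y_1=R\log(r/|O|),\qquad y_2=R(\pi/m-\varphi).
$$
In a disc $B_{2\varrho_0}$ whose radius does not depend on the solution, we have
$$
-\Delta_yu=\kappa\,(\one_D-2\Omega),\qquad\kappa=r^2/R^2,\qquad |\Omega|\le\Lambda/R<1/2 .
$$
The function $u$ is even in $y_2$ and strictly increasing in $y_2\in[0,\pi\lambda]$. So, up to a null set, $D$ is given in this disc by $|y_2|>f(y_1)$, with $f\ge0$ continuous.

\emph{Step 1: expansion.} For $0<\varrho\le\varrho_0$ we set
$$
A(\varrho)\triangleq\frac{\kappa(0)}{2\pi}\int_{\varrho<|y_1|<\varrho_0}\frac{f(y_1)}{y_1^2+f(y_1)^2}\,dy_1 .
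$$
This is a nonincreasing function of $\varrho$. We claim that
\begin{equation}\label{exp}
\big\|\varrho^{-2}u(\varrho\,\cdot)-A(\varrho)(y_2^2-y_1^2)\big\|_{C^{1,1/2}(\overline{B_1})}\le C .
\end{equation}
Write $u$ in $B_{2\varrho_0}$ as a bounded harmonic function plus the logarithmic potential of $-\Delta_yu$. Since $u$ vanishes to first order at $O$, we may subtract from each piece its Taylor polynomial of order one. After rescaling, the harmonic function and the sources in $B_{2\varrho}$ contribute $O(1)$. Up to $O(1)$, the other sources contribute their Taylor polynomial of order two. This polynomial is harmonic and even in $y_2$, so it is a multiple of $y_2^2-y_1^2$. The coefficient is
$$
\frac1{4\pi}\int_{2\varrho<|y|<2\varrho_0}\kappa\,(\one_D-2\Omega)\,\frac{y_2^2-y_1^2}{|y|^4}\,dy .
$$
With an error $O(1)$ we replace $\kappa$ by $\kappa(0)$, after which the term in $\Omega$ vanishes. With another error $O(1)$ we replace the domain of integration by $\{\varrho<|y_1|<\varrho_0,\ |y_2|>f(y_1)\}$. Then \eqref{exp} follows from
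$$
\int_f^\infty\frac{t^2-y_1^2}{(y_1^2+t^2)^2}\,dt=\frac f{y_1^2+f^2}.
$$

\emph{Step 2: $A(\varrho)\to\infty$ as $\varrho\to0$.} The function $\partial_2u$ is positive and superharmonic in the upper half-disc. Hopf's lemma gives $\partial_2u\ge c_1y_2$ near $O$ for $y_2>0$, with some $c_1>0$ depending on the solution.

Suppose that $A$ is bounded. By \eqref{exp}, a sequence of rescalings $\varrho^{-2}u(\varrho\,\cdot)$ converges in $C^1_{\rm loc}(\RR^2)$ to a function $V$ with $V(0)=0$ and $\partial_2V\ge c_1y_2$ for $y_2>0$. Because of this strict monotonicity, the functions $f(\varrho\,\cdot)/\varrho$ converge locally uniformly to the function $f_\infty$ that describes $\{V>0\}$. The integral defining $A$ is scale invariant and convergent, which forces $f_\infty\equiv0$. Thus $V\ge0$ and $-\Delta V=\kappa(0)(1-2\Omega)>0$. This is incompatible with $V(0)=0$.

Hence $A(\varrho)\to\infty$, and $u(\varrho\,\cdot)/(A(\varrho)\varrho^2)\to y_2^2-y_1^2$ in $C^1(\overline{B_1})$. The description of the zero set follows from the implicit function theorem.

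\emph{Step 3: uniqueness.} Take any sequence of such solutions with $m_k\to\infty$. A subsequence converges to a periodic profile with $U=0$ and $\nabla U=0$ at $(0,\pi\lambda)$. This profile is not the layer. So the nonnegative superharmonic function $-\partial_sU$ is positive in $\{0<s<\pi\lambda\}$, and Steps 1 and 2 apply to $U$, with $\kappa=1$ and $\Omega=0$.

Fix $\varrho_1$ such that $A(\varrho_1)>2C$ for the limit profile, with $C$ as in \eqref{exp}. The functions $f_k$ converge uniformly. So, for large $k$, we have $A_k(\varrho)\ge A_k(\varrho_1)>C$ for all $\varrho\le\varrho_1$. Now \eqref{exp} gives $u_k(y_1,0)<0$ for $0<|y_1|\le\varrho_1$. On the rest of the neck segment, $u_k<0$ by convergence and Lemma \ref{prof}(1). Thus $h=0$ and $O$ is the only zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
The first two assertions follow from Proposition \ref{corner} and Lemma \ref{geom}. On $\cC_m\cap\{h>0\}$, the gradient of $u$ does not vanish on $\{u=0\}\cap\overline S$, so the topological type of $D$ is locally constant. The component of this set that contains $S_{R_m}$ therefore consists of doubly connected V-states. The set $\cC_m\cap\{h>0\}$ is relatively compact, by Lemma \ref{break} and \eqref{ZT}. By (T2), the closure of that component meets $\{h=0\}$.
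\end{proof}

\section{Stationary patches with many holes}\label{s8}

We now prove Theorem \ref{stat}, so $\alpha\in]0,1[$. In this section $\rho$ describes a gap inside a thick annulus.

\subsection{Boundary equations}
Let $\Psi(r)$ be the radial function $K*\one_{\{1<|X|<2\}}$. It is of class $C^1$, and smooth on $]1,2[$. Clearly $\Psi'(2)<0$. Since $\Delta K>0$ away from the origin, $\Psi$ is strictly subharmonic in the unit disc, and so $\Psi'(1)>0$. This is where we use $\alpha>0$. Put $\delta_0=\frac14\min(\Psi'(1),-\Psi'(2))$, and choose $1<t_-<t_+<2$ such that
$$
\Psi'(t_\pm)=\mp\delta_0,\qquad|\Psi'|\le\delta_0\quad\text{on }[t_-,t_+].
$$
For $t\in[t_-,t_+]$ we set $L=R/t$. The annulus $\mathbb A=\{L<r<2L\}$ contains $S$ for large $R$. We introduce the two collars
$$
S^1=\{L<r<L+1\},\qquad S^2=\{2L-1<r<2L\}.
$$
The unknown is now
$$
\xi=(\rho,\rho_1,\rho_2,t)\in\cK\times\cK\times\cK\times[t_-,t_+],
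$$
where $\rho_i$ is transplanted to $S^i$ by an affine change of the radial variable. The patch will be $\one_{\mathbb A}-\sigma$, with $\sigma=\rho+\rho_1+\rho_2$. We replace \eqref{defu} by
$$
u\triangleq K*\sigma-L^{2-\alpha}\Psi(r/L)-\frac\Omega2r^2-c_0,
$$
which is the opposite of its relative stream function. The constants $\Omega$ and $c_0$ are still determined by \eqref{pin}. Lemma \ref{mono} gives $w=G_m(-\partial_\varphi\sigma)$, and \eqref{edge} holds.

Since $\alpha>0$ and $\sigma$ is supported in three annuli of bounded width, we have $|\nabla K*\sigma|\le C$. Therefore
\begin{equation}\label{Om}
R\,\Omega=-L^{1-\alpha}\Psi'(t)+O(1).
\end{equation}
By the choice of $\delta_0$, it follows that for large $R$
\begin{equation}\label{steep}
\partial_ru\le-\delta_0L^{1-\alpha}\ \text{ near }\overline{S^1},\qquad\partial_ru\ge\delta_0L^{1-\alpha}\ \text{ near }\overline{S^2}.
\end{equation}
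By \eqref{Om}, the Hessian of $u-K*\rho$ is $O(R^{-\alpha})$ within distance $\sqrt R$ of $S$. Together with \eqref{pin}, this shows that the bound $|\partial_ru|\le\Lambda$ in $\overline S$, with a new constant $\Lambda(\alpha)$, and the convergence in Lemma \ref{bound}(2) remain true. Let $\lambda_2$ be given by the proof of Lemma \ref{break} with this constant. We restrict the parameter to
$$\lambda\le\lambda_3\triangleq\max(\lambda_2,2\lambda_*).$$

Let $c_1=u(Le^{i\pi/m})$ and $c_2=u(2Le^{i\pi/m})$ be the minima of $u$ on the two circles of $\partial\mathbb A$. The oscillation of $u$ on these circles is at most $C\lambda_3$. By \eqref{steep}, for large $R$ the set $\{u=c_i\}\cap\overline{S^i}$ is a $C^1$ polar graph at distance $O(R^{\alpha-1})$ from $\partial\mathbb A$. We define
$$
\Phi(\xi)\triangleq\Big(\chi_u,\ \one_{\{u>c_1\}\cap S^1},\ \one_{\{u>c_2\}\cap S^2},\ \Pi(t-\Omega)\Big),
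$$
where $\Pi$ is the projection onto $[t_-,t_+]$. The last three components are continuous. By \eqref{Om}, $\Omega<0$ at $t_-$ and $\Omega>0$ at $t_+$. So the equation $t=\Pi(t-\Omega)$ is equivalent to $\Omega=0$.

We call $\xi$ a solution if $\rho$ satisfies \eqref{sol} and the last three components of $\xi$ are fixed by $\Phi$. We call $\xi$ radial if $\sigma$ is radial, and admissible if $M(\rho)\ge\varepsilon_0$.

\subsection{Proof of Theorem \ref{stat}}
We go through the steps of Sections \ref{s4}--\ref{s6}.

\emph{A priori estimates.} For a non-radial solution, \eqref{weq} becomes
$$
w=G_m(\nu_u+\nu_1+\nu_2),\qquad\nu_i\triangleq-\partial_\varphi\one_{\{u>c_i\}\cap S^i}\ge0 .
$$
The proof of Lemma \ref{break} uses only $w>0$, $w\ge G_m\nu_u$ and the bound on $\partial_ru$, so the lemma holds. The limit problem is unchanged, so Proposition \ref{comp} holds as well.

\emph{Spectral study.} Proposition \ref{spec}(2) applies as it stands. Part (1) remains true under the weaker hypothesis $w\le G_m(\nu_u+\nu_1+\nu_2)$. Indeed, $\nu_i$ is carried by the graph $\{u=c_i\}$, where it equals $w\,a_i\,ds$ with $a_i=r/(R|\partial_ru|)$. By \eqref{steep}, $a_i=O(R^{\alpha-1})$. We add these two graphs in the definition of $\cA_n$. All the kernels are bounded by $C|s-s'|^{-\alpha}$, so the new blocks of the symmetrized operator have norm $O(R^{(\alpha-1)/2})$. Lemma \ref{norm}, and with it the proof of (1), is therefore unchanged.

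\emph{Index.} We obtain $\lambda_1$ and the properties (a), (b), (c) as in Section \ref{s6}. We fix $m$ large and take $\lambda\in[\lambda_1,\lambda_3]$. The set $\cS$ of admissible solutions is compact. Its radial part $\cT$ consists of points with $(\rho,\rho_1,\rho_2)=(\one_S,0,0)$. All the solutions with $\lambda=\lambda_1$ are radial, and \eqref{ZT} holds.

At $\lambda_1$ we deform $\Phi$ linearly to the constant map $(\one_S,0,0,t_-)$ on the open set $\{d(u)<\eta\}$. Along this homotopy every fixed point is radial, by the modified Proposition \ref{spec}(1). The fixed points thus lie in the compact set $\{(\one_S,0,0)\}\times[t_-,t_+]$, and the slice of $\cT$ has index $1$. At $\lambda_3$ we add $\tau\sigma_0$ to $\sigma$ in the definition of $u$. Exactly as in Lemma \ref{index}, the slice of $\cT$ has index $0$.

\emph{Conclusion.} Suppose that no component of $Z=\overline{\cS\setminus\cT}$ meets both $\cT$ and $\{\lambda=\lambda_3\}$. By (T1), $Z\cap\cT$ has a compact open neighborhood $Z_1$ in $Z$ which avoids $\{\lambda=\lambda_3\}$. The slices of $\cT\cup Z_1$ then have constant index, which is a contradiction. So some component $\cC$ of $Z$ meets both sets.

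To each element of $\cC$ we associate the open set $D$ lying between the two graphs $\{u=c_1\}$ and $\{u=c_2\}$, with $\{u\ge0\}\cap\overline S$ removed. Then $\one_D=\one_{\mathbb A}-\sigma$ almost everywhere, and $-u=K*\one_D+c_0$ because $\Omega=0$. By \eqref{steep} and the proof of Lemma \ref{geom}, $D$ is a superlevel set of $-u$ near each of its boundary points. Hence $D$ is a stationary patch.

At the points of $\cC\cap\cT$, the set $D$ is the union of two concentric annuli, and $h>0$. At $\lambda=\lambda_3$ the solution is not radial, and Lemma \ref{break} gives $h<0$. By Lemma \ref{geom}, the removed set then consists of $m$ disjoint closed Jordan domains. So $D$ is connected and has $m+1$ holes. Its boundary is of class $C^{2-\alpha}$, because $\nabla u$ does not vanish there. By connectedness, $\cC$ also contains an element with $h=0$, for which the $m$ holes touch. This proves Theorem \ref{stat}. \qed

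\end{document}
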